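\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\upshape(\roman*)}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\vv}{\mathbf v}
\newcommand{\sss}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\sgap}{\gamma^{\operatorname{sh}}}

\begin{document}

\title[The union bound for shifted lonely runners]{The union bound is not asymptotically sharp for shifted lonely runners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n$ runners with distinct positive velocities and arbitrary starting points, the union bound provides a time when all are at distance at least $1/(2n)$ from the origin. The shifted Lonely Runner Conjecture predicted $1/(n+1)$. Blanco, Criado and Santos disproved it, and Poliakova showed that it fails by a constant factor, leaving open whether the union bound is asymptotically the truth.

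We prove that it is not. There is an absolute constant $\eps_0>0$ such that, for all $n\ge2$:
\begin{enumerate}[label=(\arabic*)]
\item the shifted loneliness gap is at least $(1+\eps_0)/(2n)$;
\item every cosimple zonotope with $n$ generators has covering radius at most $1-(1+\eps_0)/n$.
\end{enumerate}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{The shifted lonely runner problem}

Write $\|x\|$ for the distance from $x\in\R$ to the nearest integer.

\begin{definition}
For $\vv,\sss\in\R^n$, let
\[
\gamma(\vv;\sss):=\sup_{t\in\R}\min_i\|v_it+s_i\|,\qquad \sgap(\vv):=\inf_{\sss}\gamma(\vv;\sss).
\]
We denote by $\gamma_n$ the infimum of $\sgap(\vv)$ over all $\vv$ whose entries are non-zero and have distinct absolute values.
\end{definition}

Wills' Lonely Runner Conjecture \cite{Wills} says that $\gamma(\vv;\mathbf 0)\ge1/(n+1)$ for such $\vv$. Its shifted version \cite{BHS} said that $\gamma_n=1/(n+1)$. Blanco, Criado and Santos \cite{BCS} refuted the latter for $5\le n\le17$ and raised the problem of finding the correct value. Poliakova \cite{Poliakova} then proved that $\gamma_n\le1/(n+1+\lfloor n/287\rfloor)$.

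In the other direction, the union bound gives $\gamma_n\ge1/(2n)$, and $1/(2n)$ is attained if velocities may repeat. Poliakova points out that nothing known excludes $\gamma_n\sim1/(2n)$. Our main result excludes it.

\begin{theorem}\label{thm:main}
There is an absolute constant $\eps_0>0$ such that
\[
\gamma_n\ge\frac{1+\eps_0}{2n}\qquad\text{for every }n\ge2.
\]
\end{theorem}

Together with \cite{Poliakova}, this gives
\[
\frac{1+\eps_0}2\le n\gamma_n\le\frac{287}{288}.
\]
So neither the conjectured constant $1$ nor the trivial constant $1/2$ is correct. We do not determine the correct constant, and we do not compute $\eps_0$.

The closest earlier results concern the unshifted case $\sss=\mathbf0$. There the union bound was improved by a term of order $n^{-2}$ (see \cite{PS}), by $n^{-2}(\log n)^{1-o(1)}$ by Tao \cite{Tao}, and by $n^{-5/3-o(1)}$ by Bedert \cite{Bedert}. According to \cite{Beker}, a recent preprint of Hu and Jing gains a constant factor in that case. We have not seen that preprint and do not use it. Theorem~\ref{thm:main} gives a constant factor for all starting positions.

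\subsection*{Cosimple zonotopes}

Henze and Malikiosis \cite{HM} interpreted $1-2\sgap(\vv)$ as the covering radius $\mu$ of a lattice zonotope. A $d$-dimensional lattice zonotope $Z=\sum_i[\mathbf 0,\mathbf u_i]$ is \emph{cosimple} \cite{MSS,BCS} if there is a dependence $\sum v_i\mathbf u_i=\mathbf0$ whose coefficients are non-zero and have distinct absolute values.

\begin{corollary}
Every cosimple zonotope $Z$ with $n\ge2$ generators has $\mu(Z)\le1-(1+\eps_0)/n$.
\end{corollary}

\begin{proof}
Let $\gamma<\gamma_n$. Any point of $\R^d$ equals $\sum(s_i+tv_i)\mathbf u_i$ for some $\sss$ and all $t$. For a suitable $t$, all coefficients lie in $\Z+[\gamma,1-\gamma]$. So the lattice translates of $\sum[\gamma,1-\gamma]\mathbf u_i$, a copy of $(1-2\gamma)Z$, cover $\R^d$.
\end{proof}

\subsection*{Structure of the proof}

If the theorem fails, then the sets of times at which the runners are near the origin almost tile the circle. How two such tiles meet depends on the \emph{height} of the ratio of their velocities. At heights much larger than $n$ they meet like independent events. This alone is no contradiction, because the overlaps may accumulate on a very small set. At small heights they can fit end to end.

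Sections~\ref{sec:rigid}--\ref{sec:den} show that intermediate heights contribute little. The main steps are an inverse theorem for tiles in contact (Proposition~\ref{prop:rigid}) and a proof that a near-tiling forces most velocities to have no large primes in their denominators, relative to a suitable center (Proposition~\ref{prop:den}).

Section~\ref{sec:sparse} deals with runners whose heights to almost all others are much larger than $n$. Think of tiles at small height from one another as having the same color. If different colors were independent, the probability $\phi(g)$ that $t$ and $t+g$ have different colors would satisfy $\phi\le\phi^2$. A continuous function that goes from $0$ to nearly $1$ cannot do this.

Section~\ref{sec:dense} treats the remaining case. A run of tiles of one color must end, but we show that almost no other tile can start where it ends.

Our treatment of common divisors rests on the method of Koukoulopoulos and Maynard \cite{KM}, in the form given by Green and Walker \cite{GW}. Other borrowed ideas are credited where they are used.

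\section{Preliminaries}

\subsection{Near-tilings}

Let $\T=\R/\Z$. The closure of $\sss+\R\vv$ in $\T^n$ is a translate of a subtorus, which contains closed lines with directions arbitrarily close to $\vv$. We can also change the sign of any pair $(v_i,s_i)$. Hence we may assume that the velocities form a set $V$ of $n$ positive integers.

Put $\delta=2\gamma(\vv;\sss)$. The \emph{tiles}
\[
T_v=\{t\in\T:\|vt+s_v\|\le\delta/2\}
\]
have measure $\delta$ and cover $\T$. Write $n\delta=1+\eps$, and let $G$ be the set of points covered exactly once. The function $\sum_v1_{T_v}-1$ is non-negative and has integral $\eps$, so
\begin{equation}\label{eq:G}
|\T\setminus G|\le\eps,\qquad \sum_v|T_v\setminus G|\le2\eps .
\end{equation}
Its Fourier coefficient at $\min V$ has modulus $\sin(\pi\delta)/\pi$, and this is at most $\eps$. Thus $\eps$ is bounded away from zero for each fixed $n\ge2$.

\emph{From now on we assume that Theorem~\ref{thm:main} is false, and fix a sequence of configurations with $\eps\to0$ and $n\to\infty$.} Statements about $V$ refer to late enough terms. The symbols $o(1)$ and $o(n)$ refer to this limit, with all other parameters fixed. The exception is an $o(1)$ in an exponent, which tends to zero as the base grows. Implied constants are absolute unless stated otherwise.

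\subsection{Heights and bands}

For a pair of velocities $(v,w)$ we always write $w/v=b/a$ in lowest terms, and put
\[
\hgt(v,w)=\max(a,b),\qquad \ell=\operatorname{lcm}(v,w)=bv=aw .
\]
We write $a\sim A$ for $A\le a<2A$, with $A$ a power of two. The pair has \emph{type} $(A,B)$ if $a\sim A$ and $b\sim B$. The \emph{scale} of this type is $2\max(A,B)$.

A \emph{band} of velocity $v$ and phase $\sigma$ is a set $S=\{t:\|vt+\sigma\|\le|S|/2\}$. Its components are indexed by the integer $r\bmod v$ nearest to $vt+\sigma$. The following overlap estimates are standard.

\begin{lemma}\label{lem:band}
Let $S,S'$ be bands of velocities $v,w$ and phases $\sigma,\sigma'$. Put $\Delta=\min(|S|/a,|S'|/b)$ and $\theta(S,S')=(b|S|+a|S'|)/2$.
\begin{enumerate}
\item $|S\cap S'|\le|S||S'|+\Delta$.
\item If $p$ is prime and $p^j\nmid\ell$, the average of $|(S+\tau)\cap S'|$ over $\tau\in p^{-j}\Z/\Z$ is at most $|S||S'|+\Delta/p$.
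\item Its average over $\tau\in[0,g]$ is at most $|S||S'|(1+1/(g\ell))$.
\item Suppose that $\theta(S,S')<1/2$ and that $S$ meets $S'$. Then $|S\cap S'|\le\Delta$, and $b\sigma-a\sigma'$ is within $\theta(S,S')$ of an integer $N$. The components of $S$ that meet $S'$ are those with $br\equiv N\pmod a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The centers of the $r$-th component of $S+\tau$ and the $r'$-th component of $S'$ differ by $(br-ar'-b\sigma+a\sigma'+\ell\tau)/\ell$. Hence
\[
|(S+\tau)\cap S'|=\sum_{N\in\Z}f(N-b\sigma+a\sigma'+\ell\tau),
\]
where $f$ is even and unimodal, vanishes for $|x|\ge\theta(S,S')$, and has maximum $\Delta$ and integral $|S||S'|$. Parts (i) and (ii) compare a Riemann sum with this integral. Part (iii) uses that the period in $\tau$ is $1/\ell$. In (iv) only one $N$ can occur.
\end{proof}

\subsection{Regular ratios}

The letters $h,H$ denote powers of two, at least $16$, which we also call scales. Let
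\[
k(h)=\frac{\log h}{\log\log h},\qquad y(h)=\exp\big((\log h)^{1/2}(\log\log\log h)^{1/3}\big).
\]
For a positive rational $r$, let $\den(r)$ be its denominator, and let $\omega_h(r)$ count the primes $p\le h$ with valuation $\nu_p(r)\ne0$. An integer is \emph{$Q$-smooth} if its prime factors are at most $Q$.

\begin{definition}
We call $r$ \emph{$(K,H)$-regular} if $\omega_h(r)\le Kk(h)$ for every $h\ge H$.
\end{definition}

Under multiplication of ratios the parameters $K$ add. For $C\ge1$, an integer up to $h^C$ has $O(Ck(h))$ distinct prime factors. In particular, a ratio of height at most $H$ is $(O(1),H)$-regular.

\section{An inverse theorem for contacts}\label{sec:rigid}

We need a form of a classical lemma of Vinogradov (compare \cite[Lemma 3.2]{GT}).

\begin{lemma}\label{lem:vino}
Suppose that $\|b\xi\|\le\theta\le\eta/8$ for at least $\eta B\ge2$ integers $b\sim B$. Then $\xi=j/d+O(\theta/(\eta B))$ for some integers $j$ and $1\le d\le2/\eta$.
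\end{lemma}

\begin{proof}
Two solutions differ by some $d\le2/\eta$, so $\beta:=\|d\xi\|\le2\theta$. We may assume $\beta>0$. In each residue class modulo $d$, the values $b\xi$ pass near at most $B\beta/d+2$ integers, and each pass gives at most $4\theta/\beta$ solutions. So $\eta B\le4\theta B+8\theta d/\beta$, and $\beta/d\le16\theta/(\eta B)$.
\end{proof}

The next result says that if many pairs of thin bands meet, then they must often meet at the same components.

\begin{proposition}\label{prop:rigid}
There is an absolute $c_0\in(0,1]$ with the following property. Let $E$ be a set of coprime pairs $(a,b)$ with $a\sim A$ and $b\sim B$. Let $\sigma_a,\sigma'_b$ be real numbers and $N_{ab}$ integers with
\[
|b\sigma_a-a\sigma'_b-N_{ab}|\le\theta<\tfrac12\qquad\text{for all }(a,b)\in E.
\]
Define $r_{ab}\in\Z/a\Z$ by $br_{ab}\equiv N_{ab}$. If, for each $a$, no residue occurs for more than $M$ values of $b$, then
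\[
|E|\ll(\theta+1/A+M/B)^{c_0}AB .
\]
\end{proposition}

\begin{proof}
Suppose that $|E|\ge\eta AB$ with $\eta\le1/2$, and that $\theta$, $1/A$ and $M/B$ are at most $\eta^C$. We derive a contradiction when $C$ is large. We write $O^*(x)$ for a quantity bounded by $\eta^{-O(1)}x$, and we replace $\eta$ by a fixed power of itself a bounded number of times.

Regard $E$ as a bipartite graph. By \emph{pruning}, that is, repeatedly deleting vertices of low degree, we may assume that each $a$ has at least $\eta B$ neighbors and each $b$ at least $\eta A$. Then:

\smallskip
$(*)$ For each $b$ and each integer $1\le L\le\eta^2A/10$, there are neighbors $a<a'$ of $b$ with $L\le a'-a=O^*(L)$ that have at least $\eta^2B/3$ common neighbors.
\smallskip

Indeed, let $j=\lceil2/\eta\rceil$. Some interval of length $\lceil2jL/\eta\rceil$ contains $jL$ neighbors of $b$, hence $j$ neighbors at mutual distances at least $L$. By inclusion--exclusion, two of these have the required common neighborhood. For such a pair put $e=a'-a$ and $\xi=\sigma_{a'}-\sigma_a$. Every common neighbor $b'$ satisfies
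\begin{equation}\label{eq:diff}
\|b'\xi-e\sigma'_{b'}\|\le2\theta .
\end{equation}

\emph{Normalization.} Apply $(*)$ with $L=1$ and keep only the common neighbors $b$. Replace each $\sigma_a$ by $e\sigma_a-a\xi$, and each $\sigma'_b$ by the representative of $e\sigma'_b-b\xi$ modulo $1$ nearest to zero. This multiplies $r_{ab}$ by $e$, so the hypotheses hold with $2e\theta$ and $eM$. We may therefore assume that $|\sigma'_b|\le\theta$.

Prune, choose a vertex $b_0$, keep only the $a$ adjacent to it, and prune again. Finally subtract $a\sigma'_{b_0}/b_0$ from each $\sigma_a$ and $b\sigma'_{b_0}/b_0$ from each $\sigma'_b$. Now $\sigma'_{b_0}=0$, all $|\sigma'_b|\le3\theta$, and \eqref{eq:diff} holds with $b'=b_0$ for every pair $a<a'$.

\emph{Induction.} We claim that $|\sigma'_b|\le6\theta/L$ for all $b$ and all powers of two $L\le\eta^2A/10$. This holds for $L=1$. Assume it for $L/2$, fix $b$, and apply $(*)$. By \eqref{eq:diff}, $\|b'\xi\|=O^*(\theta)$ for all common neighbors $b'$. Lemma~\ref{lem:vino} gives $\xi=j/d+\xi_0$ with $d=O^*(1)$ and $\xi_0=O^*(\theta/B)$.

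For $b'\in\{b,b_0\}$, the number $b'j/d$ is within $O^*(\theta)<1/d$ of an integer, so it is an integer. Thus \eqref{eq:diff} becomes $|b_0\xi_0|\le2\theta$ and $|b\xi_0-e\sigma'_b|\le2\theta$. Hence $L|\sigma'_b|\le6\theta$, which proves the claim.

\emph{Conclusion.} We now have $\sigma'_b=O^*(\theta/A)$ for all $b$. Fix $a$. Its neighbors satisfy $\|b\sigma_a\|=O^*(\theta)$, so $\sigma_a=j/d+O^*(\theta/B)$ with $d=O^*(1)$. This forces $N_{ab}=bj/d$, and so $dr_{ab}\equiv j\pmod a$. The congruence has at most $d$ solutions. Therefore $\eta B\le dM=O^*(M)$, a contradiction.
\end{proof}

For the rest of the paper we fix
\[
c=c_0/3,\qquad\kappa=c^2/1000,\qquad c_1=\kappa/20,\qquad c_2=c_0c_1/20,\qquad c_3=c_2/20 .
\]

\section{Pairs of bounded height}

\subsection{Dense boxes}

We quote the following concentration lemma, with $2+\eps$ in the original equal to $2/(1-2\kappa)$.

\begin{lemma}[{\cite[Lemma 2.1]{GW}}]\label{lem:GW}
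Let $\lambda\le4/5$ and $c'\le1$, and let $(x_i)$ and $(x'_j)$ be probability vectors on $\Z$. Let $m$ be a finitely supported probability measure on $\Z^2$ with $m(i,j)\le c'\lambda^{|i-j|}(x_ix'_j)^{1/2+\kappa}$. Then $c'\ge1/9$, and for some $l$ the set $\{|i-l|+|j-l|\ge2\}$ has measure $O(\lambda^{(2+4\kappa)/(1-2\kappa)})$.
\end{lemma}

The next proposition is a structural version of the main theorem of \cite{GW}, and its proof follows theirs.

\begin{proposition}\label{prop:box}
Let $V_1,V_2\subset V$, and let $E\subset V_1\times V_2$ be a non-empty set of pairs of type $(A,B)$. Define $\rho$ by
\[
|E|=\rho\,(|V_1||V_2|)^{1/2+\kappa}(AB)^{1/2-\kappa}.
\]
Then $\rho\ll1$. Moreover, there are positive integers $a_0,b_0$ with $a_0b_0\ll\rho^{-2/\kappa}$, rationals $z_1,z_2$, and a box $\{\xi\sim X,\ \zeta\sim Z,\ \xi'\sim X',\ \zeta'\sim Z'\}$ with the following property. For a proportion $\gg\rho^3$ of its integer points, the pair $(z_1\xi/\zeta,\,z_2\xi'/\zeta')$ is in $E$ and has $a=a_0\xi\zeta'$ and $b=b_0\xi'\zeta$.
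\end{proposition}

\begin{proof}
Let $E'\subset E$ be non-empty, with projections $V_1',V_2'$. Call a prime $p$ \emph{frozen} if $\nu_p$ is constant on each projection. Let $f$ be the product of $p^{|\nu_p(w/v)|}$ over the frozen primes, and let $J$ be the number of frozen primes up to a large constant $p_0$. Choose $E'$ to maximize
\[
10^Jf^{(1-3\kappa)/2}\,|E'|\,(|V_1'||V_2'|)^{-1/2-\kappa}.
\]

Let $p$ be a prime that is not frozen, and compare $E'$ with its subsets on which $(\nu_p(v),\nu_p(w))$ is constant. The distribution of this pair of valuations satisfies Lemma~\ref{lem:GW} with $\lambda=p^{-(1-3\kappa)/2}$, and we can take $c'=1/10$ if $p\le p_0$. Hence $p>p_0$, and for some $l_p$ all but a proportion $O(p^{-1-\kappa/2})$ of the pairs satisfy $|\nu_p(v)-l_p|+|\nu_p(w)-l_p|\le1$. If $p_0$ is large, half of the pairs satisfy this for all such $p$.

Let $z_i$ have valuation $l_p$ at these primes, and the valuation of $V_i'$ at the frozen ones. Write $z_2/z_1=b_0/a_0$, $v/z_1=\xi/\zeta$ and $w/z_2=\xi'/\zeta'$ in lowest terms. Then $a_0b_0=f$, and half of the pairs have $a=a_0\xi\zeta'$ and $b=b_0\xi'\zeta$.

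Sort the velocities on each side by the dyadic ranges of $(\xi,\zeta)$ or $(\xi',\zeta')$. Since the type is fixed, these pairs join each class to $O(1)$ classes on the other side. By Cauchy--Schwarz, and by comparing $E'$ with $E$, there are classes $V_1'',V_2''$ joined by a set $E''$ of these pairs with
\[
|E''|\gg\rho\,(AB)^{1/2-\kappa}f^{-(1-3\kappa)/2}(|V_1''||V_2''|)^{1/2+\kappa}.
\]
Now $|V_1''||V_2''|\ge|E''|$, and the corresponding box has $\asymp AB/f$ points. So the density $d\le1$ of $E''$ in the box satisfies $d^{1/2-\kappa}\gg\rho f^{\kappa/2}$. All assertions follow.
\end{proof}

As a first consequence, a ratio with many small prime factors usually has large height. Estimates of this kind appear in \cite{KM,HVW}.

\begin{corollary}\label{cor:anat}
For every $C\ge1$ there is a $K$ such that the following holds for large $H$. At most $n^2H^{-C}$ pairs $(v,w)\in V^2$ admit an $h\ge H$ with
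\[
\omega_h(w/v)>Kk(h)\qquad\text{and}\qquad\hgt(v,w)\le nh^C.
\]
\end{corollary}

\begin{proof}
Fix $h$ and a type, and apply Proposition~\ref{prop:box} to these pairs with $V_1=V_2=V$. Suppose that $\rho>h^{-3C}$. If $K$ is large, $a_0b_0$ has at most $Kk(h)/2$ prime factors. So, for each pair in the box, one of $\xi,\zeta,\xi',\zeta'$ has at least $j=\lceil Kk(h)/8\rceil$ prime factors up to $h$. In any dyadic range, the proportion of such integers is at most
\[
\frac2{j!}\Big(\sum_{p\le h}\frac1p\Big)^j=h^{-K/8+o(1)}.
\]
For large $K$ this contradicts the density $\gg\rho^3$. Thus $\rho\le h^{-3C}$. Summing over types gives $O(n^2h^{-2C})$ pairs, and it remains to sum over $h$.
\end{proof}

\subsection{Velocities close to a center}

Fix a positive integer $z$, the \emph{center}. For a pair $(v,w)$, let $u$ be the integer for which $\nu_p(u)$ is the median of $\nu_p(v),\nu_p(w),\nu_p(z)$ for every $p$. Write $v/u=\alpha/\beta$ and $w/u=\alpha'/\beta'$ in lowest terms. Then
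\[
a=\alpha\beta',\qquad b=\alpha'\beta .
\]
Also, $\alpha$ and $\beta$ divide the numerator and denominator of $v/z$, and $\alpha'$ and $\beta'$ divide those of $w/z$.

Part (ii) below is a weighted Cauchy--Schwarz argument of a kind familiar from GCD sums (see \cite{ABS}).

\begin{lemma}\label{lem:schur}
Fix $K$ and let $h$ be large. Let $E\subset V_1\times V_2$ consist of pairs of height at most $h$, where $\omega_h(v/z)\le Kk(h)$ for all $v\in V_1$.
\begin{enumerate}
\item For fixed $v$, the pair $(\alpha,\beta)$ takes at most $h^{o(1)}$ values on $E$. For fixed $w$, so does $(\alpha',\beta')$.
\item Suppose that every $\beta$ is $Q$-smooth, where $Q\le h$. If $0\le s\le1/10$ and $Q^{2s}\le\log\log h$, then
\[
\sum_E\frac{\beta^s}{\sqrt{ab}}\le y(h)^{o(1)}\sqrt{|V_1||V_2|}.
\]
In particular, this always holds with $s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $w$ that occurs has $\omega_h(w/z)\le(K+O(1))k(h)$. For any fixed $x>0$, the number of values in (i) is at most $h^{2x}(1-2^{-x})^{-O_K(k(h))}=h^{2x+o(1)}$. This proves (i).

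Let $\lambda=\sqrt{\log h}/\log\log h$, and let $\psi$ be completely multiplicative with $\psi(p)=\min(\sqrt p,\lambda)$. The square of the sum in (ii) is at most
\[
\sum_E\frac{\psi(\alpha'\beta')}{\alpha'\beta'\,\psi(\alpha\beta)}\ \cdot\ \sum_E\frac{\psi(\alpha\beta)\beta^{2s}}{\alpha\beta\,\psi(\alpha'\beta')} .
\]
In the second sum, fix $w$ and bound the sum over $\alpha',\beta',\alpha,\beta$ by Euler products. The variables $\alpha',\beta'$ contribute
\[
\exp O_K\Big(\sum_{p\le\lambda^2}p^{-1/2}+k(h)/\lambda\Big).
\]
The variables $\alpha,\beta$ contribute
\[
\exp O\Big(\lambda\sum_{p\le h}p^{-1}+\lambda\sum_{p\le Q}p^{2s-1}\Big).
\]
By convexity, $p^{2s}\le1+Q^{2s}\log p/\log Q$ for $p\le Q$, so the last sum is $O(\log\log h)$. Both contributions are therefore $\exp O_K(\sqrt{\log h})=y(h)^{o(1)}$. The first sum is treated in the same way, fixing $v$.
\end{proof}

\subsection{Overlaps at intermediate heights}

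\begin{proposition}\label{prop:key}
Fix $K$. Let $(A,B)$ be a type of large scale $h$, with $\min(A,B)\ge h^{1-c_2}$. Suppose that every $v\in V_1$ has $\omega_h(v/z)\le Kk(h)$ and that $\den(v/z)$ is $y(h)$-smooth. Let $S_v,S'_w$ be bands of velocities $v,w$. Let $E\subset V_1\times V_2$ be a set of pairs of type $(A,B)$ with $\theta(S_v,S'_w)\le\theta<1/2$.

If $\pi_v$ is the proportion of components of $S_v$ that meet some $S'_w$ with $(v,w)\in E$, then
\begin{equation}\label{eq:key}
\frac1n\sum_v\pi_v\ll\sqrt{\frac BA}\,\bigg(y(h)^{-30}+\theta^c\Big(\frac{n^2}{AB}\Big)^\kappa\sqrt{\frac{|V_2|}n}\,\bigg).
\end{equation}
If the denominators are $Q$-smooth and $h$ is large in terms of $Q$, then $y(h)^{-30}$ can be replaced by $h^{-c_3}$.
\end{proposition}

\begin{proof}
Discard the pairs whose bands are disjoint. By Lemma~\ref{lem:band}(iv), each remaining pair determines a residue class modulo $a$ of components of $S_v$. For each $v$, each $a$ and each class, keep only one pair. Then $\sum\pi_v\le|E|/A$, so it suffices to bound $|E|/(n\sqrt{AB})$ by the bracket in \eqref{eq:key}.

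For the pairs with $\beta\ge h^{c_2}$, use Lemma~\ref{lem:schur}(ii) with $Q=y(h)$ and $s=\log\log\log h/(2\log Q)$. They contribute at most $y(h)^{o(1)}h^{-c_2s}\le y(h)^{-30}$. For fixed $Q$ we take $s=1/10$ and get $h^{-c_3}$.

For the pairs with $\beta<h^{c_2}$ and $\beta'\ge h^{4c_2}$, fix $w$. There are $h^{o(1)}$ choices for $(\alpha',\beta')$, at most $h^{c_2}$ for $\beta$, and at most $2Ah^{-4c_2}$ for $\alpha$. So these pairs contribute at most $h^{-2c_2}$.

Remove both kinds of pairs from $E$. By Lemma~\ref{lem:schur}(i), each $v$ now occurs with at most $M=h^{5c_2}$ values of $a$, and each $w$ with at most $M$ values of $b$. We distinguish two cases.

\emph{Case $\theta<h^{-c_1}$.} Let $E_d$ consist of the pairs with $\gcd(v,w)=d$, and let $V_{1,d},V_{2,d}$ be its projections. Proposition~\ref{prop:rigid}, with multiplicity one, gives $|E_d|\ll h^{-c_0c_1}AB$. Also $|E_d|\le|V_{1,d}||V_{2,d}|$ and $\sum_d|V_{i,d}|\le Mn$. Taking geometric means and applying Cauchy--Schwarz,
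\[
|E|\ll h^{-c_0c_1/2}Mn\sqrt{AB}=h^{-5c_2}n\sqrt{AB}.
\]

\emph{Case $\theta\ge h^{-c_1}$.} It suffices to show that $\rho\ll\theta^c$ in Proposition~\ref{prop:box}, so assume $\rho\ge h^{-c_1}$. Then $a_0b_0\ll h^{1/10}$. In the box, each $v$ occurs with at most $M$ values of $\zeta'$, and each $w$ with at most $M$ values of $\zeta$. Hence $Z,Z'\ll M\rho^{-3}\le h^{1/10}$, and so $X,X'\ge h^{3/4}$.

Fix $\zeta,\zeta'$ for which the pairs $(\xi,\xi')$ have density $\gg\rho^3$, and put $a_1=a_0\zeta'$ and $b_1=b_0\zeta$. If $\sigma_v,\sigma'_w$ are the phases of the bands, then
\[
\xi'(b_1\sigma_v)-\xi(a_1\sigma'_w)=b\sigma_v-a\sigma'_w .
\]
So Proposition~\ref{prop:rigid} applies to the pairs $(\xi,\xi')$. The residue of $(\xi,\xi')$ determines the class of $(v,w)$ modulo $\xi=a/a_1$, so the multiplicity is at most $a_1\ll h^{1/5}$. We get $\rho^3\ll(\theta+h^{-1/2})^{c_0}\ll\theta^{3c}$.
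\end{proof}

\begin{corollary}\label{cor:mass}
Fix $K$ and let $H_0$ be large. Suppose that each $v$ in a set $U\subset V$ has a scale $H(v)\ge H_0$ such that $v/z$ is $(K,H(v))$-regular and $\den(v/z)$ is $y(H(v))$-smooth. Then, for any $\tau_v\in\R$ and $0<\theta_0\le1/10$,
\[
\sum_{v\in U}\Big|(T_v+\tau_v)\cap\bigcup_{w\,:\,H(v)<\hgt(v,w)\le\theta_0n}T_w\Big|\ll y(H_0)^{-5}+\theta_0^{c/4}.
\]
\end{corollary}

\begin{proof}
Let $m$ be the contribution of one type, of scale $h$. Put $r=\min(A,B)/\max(A,B)$ and $\theta=\delta h<1/2$, so that $n^2/(AB)\asymp(\theta^2r)^{-1}$. Each pair contributes at most $2\delta/h$. Counting pairs by Lemma~\ref{lem:schur}(ii) and Proposition~\ref{prop:box},
\[
m\ll r^{1/2}\min\big(y(h),(\theta^2r)^{-\kappa}\big).
\]
If $\min(A,B)<h^{1-c_2}$, this gives $m\ll r^{1/4}y(h)^{-9}$. Otherwise Proposition~\ref{prop:key} gives
\[
m\ll r^{-1/2}\big(y(h)^{-30}+\theta^c(\theta^2r)^{-\kappa}\big).
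\]
The geometric mean of the two bounds, with weights $2/3$ and $1/3$, is $\ll r^{1/8}(y(h)^{-9}+\theta^{c/4})$. Now sum over $r$ and over $H_0<h\le2\theta_0n$.
\end{proof}

\section{Large denominators and fast runners}\label{sec:den}

We now use the covering property to obtain the smoothness required in Corollary~\ref{cor:mass}. Let $\bar v$ be a median of $V$.

\begin{definition}
A center $z$ is \emph{$\eta$-admissible} if, for each prime $p$, at least $\eta n$ velocities are divisible by $p^{\nu_p(z)}$. We let $q_z(v)$ be the maximum of $v/\bar v$ and the prime factors of $\den(v/z)$.
\end{definition}

\begin{proposition}\label{prop:den}
Fix $K$ and $0<\eta\le1/2$. Let $z$ be $\eta$-admissible and let $Q$ be large in terms of $K$ and $\eta$. Consider the velocities $v$ with $q_z(v)\ge Q$ such that $v/z$ is $(K,H)$-regular for some $H$ with $y(H)\le q_z(v)$. Their number is at most $nQ^{-1+c/20}+o(n)$.
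\end{proposition}

\begin{proof}
By \eqref{eq:G}, we may discard the $o(n)$ velocities with $|T_v\setminus G|>\eta\delta/20$. Let $U$ consist of the remaining velocities in the statement with $Q\le q_z(v)<2Q$, and put $x=|U|/n$. By a dyadic summation, it suffices to prove $x\ll_\eta Q^{-1+36\kappa/c}$. Let $H$ be the least scale with $y(H)\ge2Q$. Then $y(H)\le4Q$, and $v/z$ is $(K,H)$-regular for all $v\in U$.

For each $v\in U$ we construct a random translation $\tau_v$ and fixed, possibly empty, bands $S_w\subset T_w$ such that
\begin{gather}
(T_v\cap G)+\tau_v\subset\bigcup_wS_w,\qquad\sum_w|S_w|\le(1-\eta/2)(1+\eps),\label{eq:cover}\\
\mathbb E\,|(T_v+\tau_v)\cap S_w|\le\delta|S_w|+\delta\min\Big(\frac1{\hgt(v,w)},\sqrt{\frac2{Qab}}\,\Big).\label{eq:extra}
\end{gather}

Suppose first that $q_z(v)$ is a prime $p$ dividing $\den(v/z)$, and let $j=\nu_p(z)$. Take $\tau_v$ uniform in $p^{-j}\Z/\Z$. Let $S_w=\emptyset$ if $p^j\mid w$, and $S_w=T_w$ otherwise. The tiles with $p^j\mid w$ are invariant under $\tau_v$ and miss $T_v\cap G$. Since the tiles cover $\T$, this gives \eqref{eq:cover}. Lemma~\ref{lem:band}(ii) gives \eqref{eq:extra}.

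Suppose now that $q_z(v)=v/\bar v$. Take $\tau_v$ uniform in $[0,g]$, where $g=\delta/(2\bar v)$. Let $S_w$ consist of the initial segments of length $g$ of the components of $T_w$, or the whole components if these are shorter. Then $S_v=T_v$, and $|S_w|\le\delta/2$ for at least half of the $w$. A point that starts outside $T_w$ can only be moved into $T_w$ within $S_w$. This gives \eqref{eq:cover}. For \eqref{eq:extra}, use Lemma~\ref{lem:band}(i) and (iii), with $|S_w|\le\sqrt{\delta gw}$ and $\ell=\sqrt{vwab}$.

Put $\theta_0=Q^{-8/c}$ and sum the expected measures in \eqref{eq:cover} over $v\in U$. By Corollary~\ref{cor:mass}, the pairs with $H<\hgt(v,w)\le\theta_0n$ cover measure $O(Q^{-2})$. For the other pairs we use \eqref{eq:extra}, whose first terms add up to at most $(1-\eta/2)(1+\eps)\delta|U|$.

By Lemma~\ref{lem:schur}(ii), the second terms with height at most $H$ add up to at most $\sqrt x\,Q^{-1/2+o(1)}$. For a type of scale $h>\theta_0n$, the minimum in \eqref{eq:extra} is $\ll h^{-4\kappa}(QAB)^{-1/2+2\kappa}$. By Proposition~\ref{prop:box}, these types contribute
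\[
\ll\sqrt x\,n^{2\kappa}Q^{-1/2+2\kappa}\sum_{h>\theta_0n}(AB)^\kappa h^{-4\kappa}\ll\sqrt x\,\theta_0^{-2\kappa}Q^{-1/2+2\kappa},
\]
where the sum is over types. The measure to be covered is at least $(1-\eta/20)\delta|U|$. Hence
\[
\eta x\ll Q^{-2}+\sqrt x\,Q^{-1/2+18\kappa/c},
\]
which gives the required bound.
\end{proof}

Admissible centers can be obtained from the velocities themselves.

\begin{lemma}\label{lem:centers}
For all $K,\eta,\varsigma>0$ there are $N$ and $\eta'>0$ such that the following holds for large $H_0$. Suppose that each $v\in U\subset V$ has a scale $H(v)\ge H_0$ such that $v/v'$ is $(K,H(v))$-regular for at least $\eta n$ velocities $v'$. Then there are $N$ centers, all $\eta'$-admissible, such that for all but $\varsigma n$ elements $v\in U$ one of these centers $z$ satisfies
\[
v/z\text{ is $(3K,H(v))$-regular}\qquad\text{and}\qquad q_z(v)\le y(H(v)).
\]
\end{lemma}

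\begin{proof}
Take $N$ with $(1-\eta)^N\le\varsigma/3$. By random choice, there are $N$ velocities $v'$ such that all but $\varsigma n/3$ elements of $U$ have a $(K,H(v))$-regular ratio with one of them. Let $\eta'=\varsigma/(6N)$. For each chosen $v'$, let $z$ be its largest $\eta'$-admissible divisor.

If $p\mid v'/z$, then fewer than $\eta'n$ velocities have $\nu_p(v)=\nu_p(v')$. Let $h$ be the largest scale with $\omega_h(v'/z)>2Kk(h)$, if there is one. A velocity with $\omega_h(v/v')\le Kk(h)$ agrees with $v'$ at more than half of the primes counted by $\omega_h(v'/z)$. So there are at most $2\eta'n$ such velocities. For any other $v$ with $v/v'$ being $(K,H(v))$-regular, we have $H(v)>h$, and so $v/z$ is $(3K,H(v))$-regular.

Finally, by Proposition~\ref{prop:den} with $Q=y(H_0)$, the condition on $q_z(v)$ excludes at most $\varsigma n/(3N)$ further velocities for each center.
\end{proof}

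\section{Runners with few partners of height $O(n)$}\label{sec:sparse}

We first show that a tile, after the removal of translates of its neighbors of small height, is close to a trigonometric polynomial with few frequencies. The argument is modeled on the noise stability of Boolean formulas of small width \cite{OD}.

\begin{lemma}\label{lem:approx}
For every $\vartheta>0$ there is a $C\ge1$ with the following property. Let $R=T_v\setminus\bigcup_{w\in W}(T_w+g)$, where $g\in\R$ and all $w\in W$ have $\hgt(v,w)\le H$. Then there is a real trigonometric polynomial $P$ with
\[
\|P\|_2^2\le|R|,\qquad\|1_R-P\|_2^2\le\vartheta^3\delta,
\]
whose frequencies $\xi$ satisfy $|\xi/v|\le nH^C$ and $\den(\xi/v)\le H^C$.
\end{lemma}

\begin{proof}
Let $P$ be the part of the Fourier series of $1_R$ on these frequencies, and put $s=1/(C\log H)$. Choose a random divisor $d$ of $v$, independently at each prime, so that each divisor $d'$ of $v$ divides $d$ with probability $(d')^{-s}$. Then choose $\tau$ uniformly in $(d/v)\Z/\Z$. We have $\mathbb E\,e^{2\pi i\xi\tau}=\den(\xi/v)^{-s}$.

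Translation by $\tau$ preserves $T_v$, and it preserves $T_w$ when $a\mid d$. So a point of $T_v\setminus R$ is moved into $R$ with probability at most $1-H^{-s}\le1/C$. Thus $\mathbb E|R\triangle(R+\tau)|\le2\delta/C$. By Parseval's identity,
\[
\sum_\xi|\widehat{1_R}(\xi)|^2\big(1-\den(\xi/v)^{-s}\big)\le\delta/C .
\]
So the frequencies with $\den(\xi/v)>H^C$ have squared $L^2$ mass at most $2\delta/C$.

Next, $R$ has at most $4vH^3$ endpoints, so $|R\triangle(R+t)|\le4vH^3|t|$. Average this over $0\le t\le1/(vnH^C)$ and use Parseval's identity again. The frequencies with $|\xi/v|>nH^C$ have squared mass $O(\delta H^{3-C})$. It remains to take $C$ large.
\end{proof}

\begin{proposition}\label{prop:sparse}
For every $\varsigma>0$ there is a $D$ such that all but $\varsigma n$ velocities $v$ have $\hgt(v,w)\le Dn$ for more than $n/D$ velocities $w$.
\end{proposition}

\begin{proof}
Let $\vartheta$ be small in terms of $\varsigma$, and take $C$ from Lemma~\ref{lem:approx}. Take $K$ from Corollary~\ref{cor:anat} with exponent $12C$. Take $N$ from Lemma~\ref{lem:centers}, with both of its parameters $\eta,\varsigma$ equal to $\vartheta$. Choose $\theta_0$ small and $H_0\ge1/\vartheta$ large, so that $N(y(H_0)^{-5}+\theta_0^{c/4})\le\vartheta$. Finally, let $D=H_0^{6C}+1/(\vartheta\theta_0)$.

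Let $U$ be the set of exceptional velocities, and suppose that $\nu:=\delta|U|\ge\varsigma$. For $v\in U$, let $H(v)\ge H_0$ be the least scale such that $v/v'$ is $(K,H(v))$-regular for at least $\vartheta n$ velocities $v'$. For $w\notin U$ put $H(w)=H_0$. Call $(v,w)\in U\times V$ \emph{separated} if
\[
\hgt(v,w)>nH^{6C},\qquad\text{where }H=\max(H(v),H(w)).
\]

\emph{Only $O(\vartheta n^2)$ pairs are not separated.} Those with $H=H_0$ number at most $n^2/D$. Those with $H>H_0$ and a $(K,H/2)$-regular ratio number at most $2\vartheta n^2$, by minimality. Each of the others admits an $h\ge H/2\ge H_0$ with $\omega_h(w/v)>Kk(h)$ and $\hgt(v,w)\le nh^{12C}$. These are counted by Corollary~\ref{cor:anat}.

\emph{Choice of an offset.} For $v\in U$, let $\mathcal N_v$ be the union of the tiles $T_w$ with $\hgt(v,w)\le H(v)$. For $g\in\T$ put
\[
R_v^\pm=T_v\setminus(\mathcal N_v\mp g),\qquad\phi^\pm=\sum_{v\in U}|R_v^\pm| .
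\]
For $w\notin U$ put $R_w^\pm=T_w$. The functions $\phi^\pm$ are continuous in $g$ and vanish at $0$. Each has mean $\nu-\delta\sum_{v\in U}|\mathcal N_v|=\nu-O(\vartheta)$. So we can fix $g$ with $\phi^++\phi^-=\nu$. Changing its sign if necessary, we may assume that
\[
\phi^+\ge\nu/2\ge\phi^-.
\]

\emph{An upper bound for $\phi^+$.} Consider the points $t\in R_v^+$ with $v\in U$. By \eqref{eq:G}, at a cost $O(\eps)$ we may assume that $t$ and $t+g$ are in $G$. Let $T_w$ be the tile containing $t+g$. Then $\hgt(v,w)>H(v)$.

The points with $\hgt(v,w)\le\theta_0n$ have measure $O(\vartheta)$, by Lemma~\ref{lem:centers} and Corollary~\ref{cor:mass}. There are at most $n^2/D$ pairs with $\theta_0n<\hgt(v,w)\le n$, and each contributes at most $2\delta^2/\theta_0$. Each non-separated pair of height larger than $n$ contributes at most $2\delta^2$. So, at a total cost $O(\vartheta)$, we may assume that $(v,w)$ is separated. Since $t$ lies only in $T_v$ and $\hgt(v,w)>H(w)$, we then have $t+g\in R_w^-$.

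Let $P_v^+$ and $P_w^-$ approximate $R_v^+$ and $R_w^-$ as in Lemma~\ref{lem:approx}. Each is at least $1-\vartheta$ on its set, apart from measure $\vartheta\delta$. Each $t$ determines its pair $(v,w)$, so these exceptions cost $O(\vartheta)$ in total. Hence
\[
\phi^+\le O(\vartheta)+(1-\vartheta)^{-4}\sum_{\text{separated}}\int_\T P_v^+(t)^2P_w^-(t+g)^2\,dt .
\]
If $\xi\neq0$ is a frequency of both squares, then $\xi/v$ and $\xi/w$ have denominators at most $H^{2C}$ and numerators at most $2nH^{3C}$ in absolute value. This implies $\hgt(v,w)\le2nH^{5C}$, which is impossible for a separated pair. So each integral equals $\|P_v^+\|_2^2\|P_w^-\|_2^2$, and
\[
\phi^+\le O(\vartheta)+\phi^+(1+\eps-\nu+\phi^-)\le O(\vartheta)+\phi^+(1-\nu/2).
\]
This gives $\varsigma^2/4=O(\vartheta)$, a contradiction.
\end{proof}

\section{Runners with many partners of height $O(n)$}\label{sec:dense}

\subsection{A regular family}

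Take $K_1$ from Corollary~\ref{cor:anat} with $C=2+8/c$. Given $\varsigma>0$, take $D$ from Proposition~\ref{prop:sparse} and let $H_1$ be large. By Corollary~\ref{cor:anat}, all but $2\varsigma n$ velocities have a $(K_1,H_1)$-regular ratio with at least $n/(2D)$ velocities. So Lemma~\ref{lem:centers} applies. For all but $3\varsigma n$ velocities $v$, one of boundedly many admissible centers $z$ makes $v/z$ be $(3K_1,H_1)$-regular and has $q_z(v)\le y(H_1)$. This has two consequences.

First, all but $3\varsigma n$ velocities are at most $y(H_1)\bar v$. Put $\tau_0=\delta/\bar v$. Since $\varsigma$ is arbitrary, the quantity $m(g)=\sum_w\min(\delta,g\tau_0w)$ satisfies
\begin{equation}\label{eq:tight}
\lim_{g\to0}\limsup_{n\to\infty}m(g)=0 .
\end{equation}

Second, take $\varsigma=1/12$. We obtain constants $\eta,\eta',H_1,Q$, an $\eta'$-admissible center $z$, and a set $V'$ of at least $\eta n$ velocities such that, for all $v\in V'$,
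\[
v/z\text{ is $(3K_1,H_1)$-regular},\qquad\den(v/z)\text{ is $Q$-smooth},\qquad\bar v\le v\le Q\bar v .
\]
We fix these objects. There is an absolute $K_2$ such that, if $h\ge H_1$ and $w$ is at height at most $h$ from an element of $V'$, then $w/z$ is $(K_2,h)$-regular. By Proposition~\ref{prop:den}, for every large $h$ and every $L>0$,
\begin{equation}\label{eq:tail}
\#\{w\ge L\bar v:\ w/z\text{ is $(K_1+K_2,h)$-regular}\}\le y(h)L^{-1+c/20}n+o(n).
\end{equation}
(For $L<y(h)$ this is trivial.)

\subsection{Runs of tiles of small height must end}

\begin{lemma}\label{lem:window}
There is a scale $H\ge\max(H_1,Q)$ such that the following holds for every fixed $H'$. There are $\tau\in[0,y(H)\tau_0]$ and a set $\Omega$ of measure at least $\eta/2$ such that each $t\in\Omega$ lies in a tile $T_v$, $v\in V'$, for which:
\begin{enumerate}
\item $t+\tau$ lies in no $T_w$ with $\hgt(v,w)\le H$;
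\item $[t,t+\tau]$ meets no $T_w$ with $H<\hgt(v,w)\le H'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tiles of $V'$ cover measure at least $\eta-2\eps$ in $G$. We show that each condition removes at most $\eta/8$ of it when $H$ is large.

By Lemma~\ref{lem:band}(i) and (iii), the average of $|(T_v+\tau)\cap T_w|$ over $\tau\in[0,y(H)\tau_0]$ is at most
\[
\delta^2+\delta\min\Big(\frac1a,\frac1{y(H)b}\Big)\le\delta^2+\frac\delta{\sqrt{y(H)ab}}.
\]
There are at most $nH^2$ pairs of height at most $H$. By Lemma~\ref{lem:schur}(ii), the sum over them is at most $y(H)^{-1/3}+o(1)$. So some $\tau$ works for (i).

For (ii), consider the bands $S_v=T_v+[0,y(H)\tau_0]$ and $S'_w=T_w$. Pairs of height at most $H'$ have $\theta(S_v,S_w')=O_{H,H',Q}(1/n)$. Let $E$ be the set of relevant pairs of one type, of scale $h>H$. They remove measure at most $\delta\sum\pi_v$, in the notation of Proposition~\ref{prop:key}, and this is at most $\delta|E|/A$. There are three cases.
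\begin{itemize}
\item If $B/A<h^{-c_3}$, Lemma~\ref{lem:schur}(ii) bounds this measure by $O(y(h)h^{-c_3/2})$.
\item If $h^{-c_3}\le B/A\le h^{c_3}$, the last part of Proposition~\ref{prop:key} bounds it by $O(h^{-c_3/2})+o(1)$.
\item If $B/A>h^{c_3}$, then $w\ge\bar vh^{c_3}/2$. By \eqref{eq:tail}, there are at most $nh^{-c_3/2}+o(n)$ such $w$. Each occurs in at most $Ah^{o(1)}$ pairs, since there are $h^{o(1)}$ choices for $(\alpha',\beta')$ and for the $Q$-smooth number $\beta$, and at most $2A$ for $\alpha$.
\end{itemize}
Summing over the types gives $O(H^{-c_3/4})+o(1)$, with an implied constant independent of $H'$.
\end{proof}

\subsection{No tile can follow the end of a run}

Fix $H$ as in Lemma~\ref{lem:window}, and let $U$ be the set of velocities at height at most $H$ from some element of $V'$. For $u\in U$, the ratio $u/z$ is $(K_2,H)$-regular with $H$-smooth denominator, and $\bar v/H\le u\le HQ\bar v$. From now on, implied constants may depend on $H$.

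\begin{lemma}\label{lem:step}
For every small $g>0$ there is an $H'$ such that the following holds for all $\tau\in[0,g\tau_0]$. The points $t$ with
\[
t\in T_u\setminus T_w\qquad\text{and}\qquad t+\tau\in T_w\setminus T_u,
\]
for some $u\in U$ and some $w$ with $\hgt(u,w)>H'$, have measure
\[
O(g\,m(g)+g^{1+c/8})+o(1).
\]
\end{lemma}

\begin{proof}
Let $S_u$ consist of the final segments of length $g\tau_0$ of the components of $T_u$, translated by $\tau$. Let $S'_w$ consist of the initial segments of length $g\tau_0$ of the components of $T_w$, or the whole components if these are shorter. The points $t+\tau$ lie in the union of the sets $S_u\cap S'_w$. We have
\[
|S_u|=g\tau_0u\ll g\delta,\qquad\sum_w|S'_w|=m(g).
\]

Put $\theta_0=g^{8/c}$. If $H'$ is large, the pairs with $H'<\hgt(u,w)\le\theta_0n$ contribute $O(g^2)$, by Corollary~\ref{cor:mass}. The pairs with $\hgt(u,w)>n/g^2$ contribute $O(g\,m(g)+g^2)$, by Lemma~\ref{lem:band}(i). So assume that $\theta_0n<\hgt(u,w)\le n/g^2$.

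\emph{Removing irregular and fast partners.} Let $H_g$ be the least scale that is at least $1/g$. By Corollary~\ref{cor:anat}, at most $n^2g^{2+8/c}$ of these pairs have a ratio that is not $(K_1,H_g)$-regular. Each contributes $O(\delta^2/\theta_0)$, for a total of $O(g^2)$.

The remaining $w$ are subject to \eqref{eq:tail} with $h=H_g$, and $y(H_g)\le g^{-c/100}$. The tiles of those with $w\ge g^{-3}\bar v$ have total measure $O(g^2)+o(1)$, and we discard them. Splitting the rest at $w=g^{-1/2}\bar v$ shows that they have $\sum|S'_w|=O(g^{2/5})+o(1)$.

\emph{Pairs with $g\tau_0\ell\ge g^{1/4}$.} Since $|S'_w|/b=|S_u||S'_w|/(g\tau_0\ell)$, Lemma~\ref{lem:band}(i) gives $|S_u\cap S'_w|\le2g^{-1/4}|S_u||S'_w|$. These pairs contribute $O(g^{1+3/20})+o(1)$.

\emph{Pairs with $g\tau_0\ell<g^{1/4}$.} These have $\theta(S_u,S'_w)\le g^{1/4}$, and their types have $B/A\ll g^{-3}$. By Lemma~\ref{lem:band}(iv) and Proposition~\ref{prop:box}, the types with $B\le g^{10}A$ contribute
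\[
\ll\sum(n/A)^{2\kappa}(B/A)^{1/2-\kappa}\ll\theta_0^{-2\kappa}g^4\le g^2 .
\]
There remain $O(\log^2(1/g))$ types. Each has $AB\gg g^{10}\theta_0^2n^2$, so $(n^2/AB)^\kappa\ll g^{-26\kappa/c}$. The set $V_2$ of partners $w$ for such a type satisfies $w\ge\bar vB/(2HA)$, so \eqref{eq:tail} gives
\[
\frac BA\cdot\frac{|V_2|}n\ll y(H_g)(B/A)^{c/20}+o(1)\ll g^{-c/6}.
\]
The scales of these types tend to infinity with $n$, and Proposition~\ref{prop:key} applies. Each type contributes
\[
\ll g\cdot g^{c/4}g^{-26\kappa/c}g^{-c/12}+o(1)\le g^{1+0.14c}+o(1).
\]
Adding the contributions proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g$ be small and take $H'$ from Lemma~\ref{lem:step}. Apply Lemma~\ref{lem:window} with $HH'$ in place of $H'$. Put $J=\lceil y(H)/g\rceil$, and for $t\in\Omega$ let $t_j=t+j\tau/J$, $0\le j\le J$.

Let $v\in V'$ be the velocity associated with $t$. The point $t_0$ lies in a tile at height at most $H$ from $v$, namely $T_v$, and $t_J$ does not. So for some $j$, the point $t_j$ lies in such a tile $T_u$, while $t_{j+1}$ lies in none.

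Let $T_w$ be a tile containing $t_{j+1}$. Lemma~\ref{lem:window}(ii) gives $\hgt(v,w)>HH'$, and hence $\hgt(u,w)>H'$. Thus either $t_j\notin G$, or $t_j$ belongs to the set in Lemma~\ref{lem:step} for the step $\tau/J\le g\tau_0$. Summing over $j$,
\[
\eta/2\le J\big(\eps+O(g\,m(g)+g^{1+c/8})+o(1)\big)=O(m(g)+g^{c/8})+o(1).
\]
Let $n\to\infty$ and then $g\to0$. By \eqref{eq:tight} we get $\eta\le0$, a contradiction.
\end{proof}

\end{document}
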